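\documentclass[11pt,leqno]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\kk{\mathfrak k}
\def\lv{\mathfrak l}
\def\n{\mathfrak n}
\def\s{\mathfrak s}
\def\tor{\mathfrak t}
\def\LL{\mathcal L}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\va{\varphi}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\ip#1#2{\langle #1,#2\rangle}

\begin{document}
\title{The Wehrl inequalities for homogeneous vector bundles and for fermionic density matrices.}
\author{Claude}
\date{Autonomous unpublished manuscript}
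\maketitle

\begin{abstract}
We find the sharp bounds for the entropy and for the real moments of the pointwise norm of a normalized holomorphic section of an irreducible homogeneous vector bundle, of any rank, on a flag manifold. As a consequence, Slater determinants are extremal for the Husimi functions of fermionic reduced density matrices of every order.
\end{abstract}

\section{Introduction and notation}

Let $K$ be a compact connected Lie group and let $V$ be an irreducible unitary $K$-module with highest weight $\la$ and unit highest weight vector $v$. By the Borel--Weil theorem, $V$ is the space of holomorphic sections of a vector bundle over each flag manifold $K/L$ of $K$. The fibre is the $L$-module $E$ generated by $v$, and a vector $\psi\in V$ corresponds to the section $k\mapsto Pk^{-1}\psi$, where $P$ is the orthogonal projection onto $E$. Every irreducible homogeneous bundle with a non-zero holomorphic section arises in this way. In physics the construction goes under the name of vector coherent states \cite{RR}. The squared length
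$$U_\psi(k)=\|Pk^{-1}\psi\|^2$$
of the section is its Husimi function. It has the same integral for all unit vectors $\psi$, and the problem, which goes back to Wehrl \cite{W} and Lieb \cite{L}, is to decide how concentrated it can be. The natural candidates for the extremal vectors are the coherent states $e^{i\theta}kv$.

Most of the literature concerns line bundles, that is $E=\C v$. Lieb and Solovej proved that coherent states maximize the integral of every convex function of $U_\psi$ for $SU(2)$ \cite{LS1} and for the symmetric representations of $SU(d)$ \cite{LS2}. For the cases of equality and for stability in these settings see \cite{F,KNOT,NRT}. Sugita \cite{Su} obtained the sharp bound for the integer moments for general $K$. In the vector-valued setting, the closest result we know is that of van Haastrecht and Zhang \cite{HZ}, on matrix coefficients of vector-valued holomorphic discrete series. The arguments of \cite{Su} and \cite{HZ} multiply sections together, and so they apply to integer powers of the Husimi function only.

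We solve the problem for the entropy and for all real moments, for bundles of arbitrary rank. More precisely, suppose that $E\neq V$, let $\rho$ be half the sum of the positive roots, and let $\Delta(\n)$ be the set of positive roots which are not roots of $L$. Put
\begin{equation}\label{defD}
D(\mu)=\prod_{\gamma\in\Delta(\n)}\frac{(\rho,\gamma)}{(\mu+\rho,\gamma)},\qquad
a=\min\Big\{\frac{(\rho,\gamma)}{(\la,\gamma)}:\ \gamma\in\Delta(\n),\ (\la,\gamma)>0\Big\}.
\end{equation}
We prove in Theorem~\ref{main} that every unit vector $\psi$ satisfies
$$\int_KU_\psi^p\,dk\leq D(p\la)\qquad\text{for } p>1\text{ and for } -a<p<0,$$
that the opposite inequality holds for $0<p<1$, and that
$$-\frac{\dim V}{\dim E}\int_KU_\psi\log U_\psi\,dk\geq\sum_{\gamma\in\Delta(\n)}\frac{(\la,\gamma)}{(\la+\rho,\gamma)}.$$
Coherent states give equality, and their moments of order $p\leq-a$ are infinite. If $L$ contains no simple factor of $K$, then there are no other cases of equality, and each deficit controls the squared distance from $\psi$ to the coherent states. These inequalities come from one for all convex functions $\Phi$ such that $y^{2+a}\Phi''(y)$ is non-decreasing (Theorem~\ref{convex}). We have not been able to remove this condition on $\Phi$ for general bundles of higher rank.

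The proof is by a maximum principle. We add up the second variations of $\int\Phi(U_\psi)dk$ along the complexification of $K$. Summing second variations over a symmetric family of directions is a device familiar from \cite{FL}, and the operator we obtain is the generator of the continuous isotropic measurement of \cite{SJRKD,JC}. The result involves the moment map of $\psi$ and the moment maps of the values $Pk^{-1}\psi$ of the section. For a line bundle these values are all multiples of $v$, and their normalized moment map is constant. In higher rank it varies with $k$ and $\psi$, and the main step is to show that on average it is at least as long as the gradient coming from $\psi$ (Proposition~\ref{comparison}). We do this by deforming high tensor powers of $\psi$ with the Casimir operator and applying Berndtsson's theorem on direct images \cite{B}. That tensor powers detect the moment map is an idea used by Keyl and Werner \cite{KW}.

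The last section deals with $V=\Lambda^n\C^d$ and the Grassmannian of $q$-planes. There $U_\psi$ is the Husimi function of the $q$-particle reduced density matrix of the fermionic state $\psi$, and we find that its entropy is smallest exactly for Slater determinants. This is the phase space counterpart of a conjecture of Carlen, Lieb and Reuvers \cite{CLR} on the von Neumann entropy, which we do not address.

Our conventions are as follows. Scalar products are linear in the first variable, and $dk$ is the normalized Haar measure. Since the centre of $K$ acts on $V$ by scalars, we assume in the proofs that $K$ is semisimple and simply connected. Its complexification $G$, with Lie algebra $\g$, acts on every finite dimensional unitary $K$-module, and the elements of $\s=i\kk$ act by self-adjoint operators. We fix an invariant scalar product $(\cdot,\cdot)$ on $\s$, with norm $|\cdot|$ and orthonormal basis $(H_j)$. Weights of the maximal torus $T$ are regarded as elements of $i\tor\subset\s$. The fundamental weight attached to a simple root $\beta$ is $\omega_\beta$. The irreducible module with highest weight $\mu$ is $V_\mu$, and the Casimir operator $\sum_jH_j^2$ acts on it by $c(\mu)=|\mu|^2+2(\mu,\rho)$. For the standard facts on roots and weights we refer to \cite{Kn}.

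\bigskip
\noindent{\bf Keywords.} Wehrl entropy, homogeneous vector bundle, coherent state, moment map, reduced density matrix.

\bigskip
\noindent{\bf 2020 Mathematics Subject Classification:} 22E46, 32M10, 81R30.

\section{The Husimi function of a homogeneous vector bundle}

\subsection{The bundle and its coherent states}

Fix a set $S$ of simple roots. Let $L\supset T$ be the connected subgroup of $K$ whose roots are the roots in the span of $S$. Let $\lv$ be its complexified Lie algebra, $W_L$ its Weyl group and $w_L$ the longest element of $W_L$. The set $\Delta(\n)$ of the remaining positive roots is $W_L$-invariant. We write $\n$ and $\n^-$ for the sums of the root spaces of $\Delta(\n)$ and $-\Delta(\n)$, and $Q$ for the parabolic subgroup with Lie algebra $\lv\oplus\n$. Then $K/L=G/Q$.

The subspace $E_\mu$ of $V_\mu$ annihilated by $\n$ is the irreducible $L$-module with highest weight $\mu$. It is also the eigenspace of $\omega=\sum_{\beta\notin S}\omega_\beta\in\s$ for its largest eigenvalue $(\mu,\omega)$. Let $P_\mu$ be the orthogonal projection onto it. By Schur's lemma and by Weyl's dimension formula for $K$ and for $L$,
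\begin{equation}\label{schur}
\int_KkP_\mu k^{-1}\,dk=\frac{\dim E_\mu}{\dim V_\mu}=D(\mu).
\end{equation}
We write $V,E,P$ for $V_\la,E_\la,P_\la$ and assume throughout that $E\neq V$. By (\ref{schur}), the number $a$ in (\ref{defD}) is then well defined and positive.

\begin{definition}
The \textit{Husimi function} of a unit vector $\psi\in V$ is $U_\psi(k)=\|Pk^{-1}\psi\|^2$, $k\in K$. We call $\psi$ \textit{coherent} if it is a multiple of $kv$ for some $k\in K$, and we put
$$\delta(\psi)=1-\max_{k\in K}|\ip{\psi}{kv}|^2 .$$
\end{definition}

Thus $\delta(\psi)$ is the squared distance from $\psi$ to the cone $\C Kv$.

We shall often use the tensor powers $V^{\otimes N}$. The operator $P^{\otimes N}$ is the spectral projection of $\omega$ on $V^{\otimes N}$ for the largest eigenvalue $N(\la,\omega)$. Hence it commutes with the Casimir operator $C_N$ of $V^{\otimes N}$ and leaves every submodule invariant. On an irreducible submodule with highest weight $\mu$ it equals $P_\mu$ if $(\mu,\omega)=N(\la,\omega)$, and it is zero otherwise.

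\begin{proposition}\label{coherent}
If $\psi$ is coherent, then $\int_KU_\psi^p\,dk=D(p\la)$ for $p>-a$. For $p\leq -a$ the integral is infinite.
\end{proposition}

\begin{proof}
The vector $\psi^{\otimes N}$ lies in $V_{N\la}\subset V^{\otimes N}$ and $U_\psi(k)^N=\|P^{\otimes N}k^{-1}\psi^{\otimes N}\|^2$. So $\int U_\psi^Ndk=D(N\la)$ for $N=1,2,\dots$, by (\ref{schur}). These are the moments of
$$\prod_{\gamma\in\Delta(\n)}x_\gamma^{(\la,\gamma)/(\rho,\gamma)},$$
where the $x_\gamma$ are independent and uniformly distributed on $[0,1]$. A bounded random variable is determined in law by its moments. Hence $U_\psi$ has the law of this product, and both assertions follow.
\end{proof}

\subsection{The moment map}

\begin{definition}
The \textit{moment map} $m:V\to\s$ is given by $m(\xi)=\sum_j\ip{H_j\xi}{\xi}H_j$.
\end{definition}

We have $m(k\xi)={\rm Ad}(k)m(\xi)$ and $m(v)=\la$. Expanding $C_N$ we get, for a unit vector $\xi$,
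\begin{equation}\label{casimir}
\ip{C_N\xi^{\otimes N}}{\xi^{\otimes N}}=Nc(\la)+N(N-1)|m(\xi)|^2 .
\end{equation}
The next lemma is a quantitative form of a result of Delbourgo and Fox \cite{DF}.

\begin{lemma}\label{moment}
There is $b>0$ such that $|m(\psi)|^2\leq|\la|^2-b\,\delta(\psi)$ for every unit vector $\psi\in V$.
\end{lemma}

\begin{proof}
Replacing $\psi$ by some $k\psi$, we may assume that $m=m(\psi)$ is a dominant element of $i\tor$. Its largest eigenvalue on $V$ is then $(\la,m)$. Letting $\la\in\s$ act on $V$, we obtain
$$|m|^2=\ip{m\psi}{\psi}\leq(\la,m)=\ip{\la\psi}{\psi}.$$
Every weight $\mu\neq\la$ of $V$ satisfies $|\mu|\leq|\la|$, and hence $(\la,\la-\mu)>0$. If $b$ is the least of these numbers, then $\ip{\la\psi}{\psi}\leq|\la|^2-b(1-|\ip{\psi}{v}|^2)$.
\end{proof}

\subsection{The integer moments}

\begin{definition}
We call $S$ \textit{effective} if it contains no connected component of the Dynkin diagram, that is, if $L$ contains no simple factor of $K$.
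\end{definition}

If $S$ is effective, then $\Delta(\n)$ spans $i\tor$. Indeed, its span is $W_L$-invariant and contains the simple roots outside $S$. If it contains a simple root $\beta$ adjacent to $\alpha\in S$, then it contains $\beta-s_\alpha\beta$, which is a non-zero multiple of $\alpha$.

The following proposition extends the argument of \cite{Su}. We need it only for the cases of equality and for stability.

\begin{proposition}\label{integer}
Let $S$ be effective and let $N\geq2$ be an integer. There is $b_N>0$ such that
$$\int_KU_\psi^N\,dk\leq D(N\la)-b_N\,\delta(\psi)$$
for every unit vector $\psi\in V$.
\end{proposition}

\begin{proof}
The integral equals $\ip{R\psi^{\otimes N}}{\psi^{\otimes N}}$, where $R=\int kP^{\otimes N}k^{-1}dk$. By (\ref{schur}), $R$ acts on the isotypic component of highest weight $\mu$ by $D(\mu)$ if $(\mu,\omega)=N(\la,\omega)$, and by $0$ otherwise.

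In the first case $N\la-\mu$ is a sum of roots from $S$. Since $\mu+\rho$ and $N\la+\rho$ are dominant, $\mu+\rho$ lies in the convex hull of $W_L(N\la+\rho)$, and it is a vertex of this polytope only if $\mu=N\la$. On the polytope, the function $x\mapsto\sum_{\gamma\in\Delta(\n)}\log(x,\gamma)$ is well defined and $W_L$-invariant. It is strictly concave because $\Delta(\n)$ spans $i\tor$. So it attains its minimum exactly at the vertices, and $D(\mu)<D(N\la)$ for $\mu\neq N\la$.

Let $\theta$ be the squared norm of the component of $\psi^{\otimes N}$ in $V_{N\la}$. We have shown that $\int U_\psi^Ndk\leq D(N\la)-b'(1-\theta)$, with $b'>0$ independent of $\psi$. As $C_N\geq0$, (\ref{casimir}) gives
$$\theta\,c(N\la)\leq Nc(\la)+N(N-1)|m(\psi)|^2=c(N\la)-N(N-1)\big(|\la|^2-|m(\psi)|^2\big).$$
It remains to apply Lemma~\ref{moment}.
\end{proof}

\section{The Wehrl inequalities for homogeneous vector bundles}

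In this section $\psi$ is a unit vector. Under the integral sign we abbreviate
$$\xi=Pk^{-1}\psi,\qquad U=U_\psi(k)=\|\xi\|^2 .$$

\subsection{A second variation formula}

\begin{definition}
For a $C^2$ function $F$ on the unit sphere of $V$, let
$$\LL F(\psi)=\frac14\sum_j\frac{d^2}{dt^2}\Big|_{t=0}\ \|e^{tH_j}\psi\|^2\left(F\Big(\frac{e^{tH_j}\psi}{\|e^{tH_j}\psi\|}\Big)-F(\psi)\right).$$
\end{definition}

The operator $\LL$ is linear. If $F$ has a maximum at $\psi$, then each of these functions of $t$ has a maximum at $0$, and so $\LL F(\psi)\leq0$.

\begin{proposition}\label{variation}
Let $\Phi\in C^2[0,1]$ and $F(\psi)=\int_K\Phi(U_\psi)\,dk$. Then
$$\LL F(\psi)=\int_K\Phi''(U)\Big(|m(\xi)|^2-2U\re\ip{k^{-1}m(\psi)\psi}{\xi}+U^2|m(\psi)|^2\Big)\,dk .$$
\end{proposition}

\begin{proof}
We differentiate under the integral sign. For fixed $k$, the second derivative in the direction $H$ is a quadratic form in $H\in\s$, so we may compute its trace in the basis $({\rm Ad}(k)H_j)$. Put $\va=k^{-1}\psi$, $c=c(\la)$ and
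$$r_j(t)=\|e^{tH_j}\va\|^2,\qquad u_j(t)=\|Pe^{tH_j}\va\|^2,$$
$$m_j=\ip{H_j\va}{\va},\qquad z_j=\ip{H_j\va}{\xi},\qquad B=\sum_j\|PH_j\va\|^2 .$$
At $t=0$ we have $r_j'=2m_j$, $u_j'=2\re z_j$, $\sum r_j''=4c$, $\sum u_j''=2cU+2B$ and
$$\big(r_j\Phi(u_j/r_j)\big)''=\Phi'(U)u_j''+\big(\Phi(U)-U\Phi'(U)\big)r_j''+\Phi''(U)(u_j'-Ur_j')^2 .$$
We sum over $j$, integrate, and subtract $4cF(\psi)$. This gives
\begin{equation}\label{first}
4\LL F(\psi)=\int_K\Big(2\Phi'(U)(B-cU)+4\Phi''(U)\sum_j(\re z_j-Um_j)^2\Big)dk .
\end{equation}
Since $e^{itH_j}\in K$, the integral $\int\Phi(\|Pe^{itH_j}k^{-1}\psi\|^2)dk$ does not depend on $t$. Differentiating it twice and summing over $j$, we get
\begin{equation}\label{second}
0=\int_K\Big(2\Phi'(U)(B-cU)+4\Phi''(U)\sum_j(\im z_j)^2\Big)dk .
\end{equation}
By (\ref{first}) and (\ref{second}),
$$\LL F(\psi)=\int_K\Phi''(U)\,\re\sum_j(z_j-Um_j)^2\,dk .$$
Here $\sum m_j^2=|m(\psi)|^2$ and $\sum m_jz_j=\ip{k^{-1}m(\psi)\psi}{\xi}$.

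It remains to see that $\sum z_j^2=|m(\xi)|^2$. Consider the complex linear functional $z(X)=\ip{X\va}{\xi}$ on $\g$, and extend $(\cdot,\cdot)$ bilinearly to $\g$. Choose an orthonormal basis $(Y_i)$ of $\lv\cap\s$ and root vectors with $(X_\gamma,X_{-\gamma})=1$. Then
\begin{equation}\label{square}
\sum_jz(H_j)^2=\sum_iz(Y_i)^2+2\sum_{\gamma\in\Delta(\n)}z(X_\gamma)z(X_{-\gamma}).
\end{equation}
The adjoint of $X_{-\gamma}$ lies in $\n$ and annihilates $\xi$, so the last sum vanishes. Moreover $Y_i$ commutes with $P$, so that $z(Y_i)=\ip{Y_i\xi}{\xi}$. Hence the right-hand side of (\ref{square}) does not change when $\va$ is replaced by $\xi$. After this replacement the left-hand side is $|m(\xi)|^2$.
\end{proof}

\subsection{A plurisubharmonic function}

We use the following case of \cite[Theorem 1.2]{B}, in which the fibration is trivial and the line bundle is the anticanonical bundle of the fibre.

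\begin{theorem}[Berndtsson]\label{berndtsson}
Let $X$ be a compact connected K\"ahler manifold and let $\nu_w$ be smooth positive volume forms on $X$, depending smoothly on $w\in\C^l$. Suppose that, in local holomorphic coordinates $z$, the density of $\nu_w$ with respect to Lebesgue measure is $e^{-\phi(z,w)}$ with $\phi$ plurisubharmonic in $(z,w)$. Then $w\mapsto-\log\int_X\nu_w$ is plurisubharmonic.
\end{theorem}

\begin{lemma}\label{psh}
For every $N\geq1$ the function
$$J_N(\Psi)=-\log\int_K\big(1+\|P^{\otimes N}k^{-1}\Psi\|^2\big)^{-a/N}dk$$
is plurisubharmonic on $V^{\otimes N}$.
\end{lemma}

\begin{proof}
Write $g\in G$ in its Iwasawa decomposition $g=ke^An$, $A\in i\tor$, and put $\ell_\mu(g)=2(\mu,A)$ for $\mu\in i\tor$. If $v_\mu$ is a unit highest weight vector of weight $\mu$, then $\ell_\mu(g)=\log\|gv_\mu\|^2$. Since $\ell_\mu$ is linear in $\mu$, it is plurisubharmonic on $G$ for every dominant $\mu$, integral or not.

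Let $\sigma=\rho+w_L\rho$ be the sum of the roots in $\Delta(\n)$. The manifold $X=G/Q$ is covered by the charts $z\mapsto g(z)Q$, where $g(z)=k_0\exp z$ with $z\in\n^-$ and $k_0\in K$ fixed. The Jacobian of $e^An$ at the base point of $X$ is $e^{-2(\sigma,A)}$. Therefore, in these charts, the $K$-invariant measure on $X$ has density $e^{-\ell_\sigma(g(z))}$, up to a constant factor.

Let $\la'=\sum_{\alpha\in S}(-w_L\la,\alpha^\vee)\omega_\alpha$. This weight is dominant and integral, and $E_{\la'}$ is dual to $E$ as a module over $[\lv,\lv]$. So $E\otimes E_{\la'}$ contains an $[\lv,\lv]$-invariant unit vector
$$\Omega=(\dim E)^{-1/2}\sum_ie_i\otimes e_i',$$
where $(e_i)$ and $(e_i')$ are orthonormal bases of $E$ and $E_{\la'}$. It is annihilated by $\n$, and the centre of $L$ acts on it by a character. Hence it is a highest weight vector in $V\otimes V_{\la'}$. Its weight is the sum of the lowest weight of $E$ and the highest weight of $E_{\la'}$, namely $\eta=w_L\la+\la'$.

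We claim that $\sigma-a\eta$ is dominant. Both $\sigma$ and $\eta$ are orthogonal to $S$. If $\beta\notin S$ is a simple root, then $\gamma=w_L\beta\in\Delta(\n)$ and
$$a(\eta,\beta)=a(\la,\gamma)\leq(\rho,\gamma)=(w_L\rho,\beta)\leq(\sigma,\beta),$$
which proves the claim.

For $\Psi\in V^{\otimes N}$ let $s_\Psi(g)\in V_{\la'}^{\otimes N}$ be the vector obtained from $(g\Omega)^{\otimes N}\in V^{\otimes N}\otimes V_{\la'}^{\otimes N}$ by applying $\ip{\cdot}{\Psi}$ to the first factor. It is holomorphic in $(g,\overline\Psi)$. Since $g\Omega=e^{(\eta,A)}k\Omega$, we have
$$(\dim E)^N\|s_\Psi(g)\|^2=\|g\Omega\|^{2N}\,\|P^{\otimes N}k^{-1}\Psi\|^2 .$$
The integrand in the definition of $J_N$ is a function on $K/L=X$. By the last formula, its product with the invariant measure has, up to a constant factor, the density $e^{-\phi}$ with
$$\phi=\frac aN\log\Big(\|g(z)\Omega\|^{2N}+(\dim E)^N\|s_\Psi(g(z))\|^2\Big)+\ell_{\sigma-a\eta}(g(z)).$$
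Both terms are smooth and plurisubharmonic in $(z,\overline\Psi)$. By Theorem~\ref{berndtsson}, $J_N$ is plurisubharmonic in $\overline\Psi$, and hence in $\Psi$.
\end{proof}

\subsection{A comparison of moment maps}

We now move $\psi$ by $e^{\tau H}$ and at the same time shrink each value of the section, at a rate given by its own moment map. Put $\kappa(\zeta)=|m(\zeta)|/\|\zeta\|^2$ for $\zeta\in V\setminus\{0\}$, and $\kappa(0)=0$. By Lemma~\ref{moment}, $0\leq\kappa\leq|\la|$.

\begin{definition}
For $H\in\s$, $\tau\geq0$ and $k\in K$, let
$$\xi_\tau=Pk^{-1}e^{\tau H}\psi,\qquad \widetilde U_\tau(k)=\|\xi_\tau\|^2\,e^{-2\tau|H|\kappa(\xi_\tau)} .$$
For $r>0$ let $\Theta_r(y)=1-(r/y)^a$ if $y>r$, and $\Theta_r(y)=0$ if $0\leq y\leq r$.
\end{definition}

\begin{lemma}\label{shrink}
We have $\widetilde U_\tau\leq1$ and $\int_K\Theta_r(\widetilde U_\tau)\,dk\leq\int_K\Theta_r(U)\,dk$ for all $\tau\geq0$ and $r>0$.
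\end{lemma}

\begin{proof}
On $V^{\otimes N}$ consider $\Lambda=|H|\,C_N^{1/2}$, which commutes with $G$ and with $P^{\otimes N}$. Taking a basis $(H_j)$ whose first vector is proportional to $H$, we see that $H^2\leq\Lambda^2$ on $V^{\otimes N}$. As $H$ and $\Lambda$ commute, it follows that $\Lambda-H\geq0$. For $\tau\in\C$ put
$$\Psi_\tau=e^{-\tau(\Lambda-H)}\psi^{\otimes N},\qquad f(\tau)=J_N(r^{-N/2}\Psi_\tau).$$

By Lemma~\ref{psh}, $f$ is subharmonic. For real $t$ we have $\Psi_{\tau+it}=e^{-it\Lambda}e^{itH}\Psi_\tau$. The unitary operator $e^{-it\Lambda}$ commutes with $P^{\otimes N}k^{-1}$, and $e^{itH}$ belongs to $K$. Hence $f(\tau+it)=f(\tau)$, and $f$ is convex on $\R$. It is bounded on $[0,\infty)$, because $\|\Psi_\tau\|\leq1$ there. A convex function which is bounded on $[0,\infty)$ is non-increasing, so $f(\tau)\leq f(0)$ for $\tau\geq0$. This means that
\begin{equation}\label{mono}
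\int_K\big(1+r^{-N}\|P^{\otimes N}k^{-1}\Psi_\tau\|^2\big)^{-a/N}dk\geq\int_K\big(1+(U/r)^N\big)^{-a/N}dk .
\end{equation}

Now $P^{\otimes N}k^{-1}\Psi_\tau=e^{-\tau\Lambda}\xi_\tau^{\otimes N}$. The function $x\mapsto e^{-2\tau|H|\sqrt x}$ is convex on $[0,\infty)$. So Jensen's inequality and (\ref{casimir}) give
$$1\geq\|P^{\otimes N}k^{-1}\Psi_\tau\|^2\geq y_N(k)^N,\qquad
y_N(k)=\|\xi_\tau\|^2\exp\Big(-2\tau|H|\sqrt{\kappa(\xi_\tau)^2+c(\la)/N}\Big).$$
Since $y_N\to\widetilde U_\tau$ pointwise, we get $\widetilde U_\tau\leq1$. Moreover, by (\ref{mono}),
$$\int_K\big(1+(y_N/r)^N\big)^{-a/N}dk\geq\int_K\big(1+(U/r)^N\big)^{-a/N}dk .$$
The integrands are bounded by $1$, and as $N\to\infty$ they tend to $1-\Theta_r(\widetilde U_\tau)$ and $1-\Theta_r(U)$ respectively. The lemma follows by dominated convergence.
\end{proof}

\begin{definition}
A convex function $\Phi\in C^2(0,1]$ is \textit{admissible} if $y^{2+a}\Phi''(y)$ is non-decreasing. We put $\Phi(0)=\lim_{y\to0}\Phi(y)\in(-\infty,+\infty]$.
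\end{definition}

\begin{proposition}\label{comparison}
Let $\Phi\in C^2[0,1]$ be admissible. Then, for every $H\in\s$,
\begin{equation}\label{key}
\int_KU\Phi''(U)\re\ip{k^{-1}H\psi}{\xi}\,dk\leq|H|\int_KU\Phi''(U)\,|m(\xi)|\,dk .
\end{equation}
Consequently $F(\psi)=\int_K\Phi(U_\psi)dk$ satisfies
\begin{equation}\label{sub}
\LL F(\psi)\geq\int_K\Phi''(U)\big(|m(\xi)|-U|m(\psi)|\big)^2dk\geq0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Theta(y)=\int_0^yx\Phi''(x)\,dx$. The function $r^{2+a}\Phi''(r)$ is continuous, non-decreasing and zero at $0$. So there is a positive measure $\nu$ on $(0,1]$ with $\int_0^yar^a\,d\nu(r)=y^{2+a}\Phi''(y)$. Since $\Theta_r'(y)=ar^ay^{-a-1}$ for $y>r$, we have $\int\Theta_r'(y)\,d\nu(r)=y\Phi''(y)$. By Tonelli's theorem, $\Theta=\int\Theta_r\,d\nu(r)$ on $[0,1]$. Lemma~\ref{shrink} now yields
$$\int_K\frac{\Theta(\widetilde U_\tau)-\Theta(U)}{\tau}\,dk\leq0,\qquad\tau>0 .$$

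As $\kappa$ is bounded, the quotient $(\widetilde U_\tau-U)/\tau$ is bounded uniformly for $k\in K$ and $0<\tau\leq1$. When $\tau\to0$ it tends to
$$2\re\ip{k^{-1}H\psi}{\xi}-2|H|\,|m(\xi)| .$$
If $\xi\neq0$, this follows from the continuity of $\kappa$ at $\xi$. If $\xi=0$, it follows from $\widetilde U_\tau=O(\tau^2)$. Since $\Theta\in C^1[0,1]$, dominated convergence gives (\ref{key}).

Finally we insert (\ref{key}), with $H=m(\psi)$, in the formula of Proposition~\ref{variation}. This gives (\ref{sub}).
\end{proof}

\subsection{The extremal sections}

\begin{theorem}\label{convex}
For every admissible function $\Phi$ and every unit vector $\psi\in V$,
$$\int_K\Phi(U_\psi)\,dk\leq\int_K\Phi(U_v)\,dk .$$
\end{theorem}

\begin{proof}
Suppose first that $\Phi\in C^2[0,1]$, and let $F(\psi)$ be the left-hand side. Put $F_0(\psi)=\int|\ip{\psi}{kv}|^4dk>0$. We apply (\ref{sub}) to $F$, and also to $F_0$, which is the case $S=\emptyset$, $\Phi(y)=y^2$. In that case $|m(\xi)|=U|\la|$. Hence, for $\ve>0$,
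$$\LL(F+\ve F_0)(\psi)\geq2\ve F_0(\psi)\big(|\la|-|m(\psi)|\big)^2 .$$
Let $\psi_\ve$ be a point where $F+\ve F_0$ attains its maximum on the unit sphere. There the left-hand side is at most $0$. So $|m(\psi_\ve)|=|\la|$, and $\psi_\ve$ is coherent by Lemma~\ref{moment}. Both $F$ and $F_0$ are constant on the coherent states. Therefore $F(\psi)+\ve F_0(\psi)\leq F(v)+\ve F_0(v)$ for all $\psi$, and we let $\ve$ tend to $0$.

In general, choose continuous non-decreasing functions $\chi_l:[0,1]\to[0,1]$ which vanish near $0$ and which increase to $1$ on $(0,1]$ as $l\to\infty$. The functions
$$\Phi_l(y)=\Phi(1)+\Phi'(1)(y-1)+\int_y^1(x-y)\chi_l(x)\Phi''(x)\,dx$$
belong to $C^2[0,1]$, are admissible and increase to $\Phi$ on $[0,1]$. The theorem follows by monotone convergence.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $\psi\in V$ be a unit vector. Then
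\begin{enumerate}
\item $\displaystyle\int_KU_\psi^p\,dk\leq D(p\la)$ for $p>1$ and for $-a<p<0$;
\item $\displaystyle\int_KU_\psi^p\,dk\geq D(p\la)$ for $0<p<1$;
\item $\displaystyle-\frac{\dim V}{\dim E}\int_KU_\psi\log U_\psi\,dk\geq\sum_{\gamma\in\Delta(\n)}\frac{(\la,\gamma)}{(\la+\rho,\gamma)}$;
\item $\displaystyle\int_K\log U_\psi\,dk\geq-\sum_{\gamma\in\Delta(\n)}\frac{(\la,\gamma)}{(\rho,\gamma)}$.
\end{enumerate}
Equality holds if $\psi$ is coherent. If $S$ is effective, then in each case the two sides differ by at least $C\delta(\psi)$, where $C>0$ does not depend on $\psi$. In particular, equality then holds only for coherent states.
\end{theorem}

\begin{proof}
For $p>-a$ let $\Phi_p(y)=y^p/(p(p-1))$ if $p\neq0,1$, and let $\Phi_1(y)=y\log y$ and $\Phi_0(y)=-\log y$. In all cases $\Phi_p''(y)=y^{p-2}$, so $\Phi_p$ is admissible. The integrals $\int\Phi_p(U_v)dk$ are given by Proposition~\ref{coherent}; for $p=0$ and $p=1$ one differentiates the formula of that proposition with respect to $p$. Thus the four inequalities follow from Theorem~\ref{convex}, with equality for coherent states.

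Let $S$ be effective. Choose an integer $N\geq\max(p,2)$ and put $\ve=(p+a)/(N+a)$. The function $y^{p+a}-\ve y^{N+a}$ is non-negative and non-decreasing on $(0,1]$. Hence $\Phi_p-\ve\Phi_N$ is admissible. By Theorem~\ref{convex} and Proposition~\ref{integer},
$$\int_K\big(\Phi_p(U_v)-\Phi_p(U_\psi)\big)dk\geq\ve\int_K\big(\Phi_N(U_v)-\Phi_N(U_\psi)\big)dk\geq\frac{\ve\,b_N}{N(N-1)}\,\delta(\psi).$$
This proves the last assertions.
\end{proof}

\begin{remark}
The Husimi function ${\rm Tr}(Pk^{-1}\varrho k)$ of a density matrix $\varrho$ on $V$ is a convex combination of functions $U_\psi$. So Theorem~\ref{convex} and the four inequalities of Theorem~\ref{main} hold for it as well. Some hypothesis on $S$ is needed for uniqueness: if $K=K_1\times K_2$ and $K_2\subset L$, then every unit vector $\psi_1\otimes\psi_2$ with $\psi_1$ coherent gives equality.
\end{remark}

The realizations of one vector over the different flag manifolds of $K$ can also be compared with each other.

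\begin{corollary}
Let $S\subset S'$, and denote the objects attached to $S'$ by a prime. For every unit vector $\psi$ and every $p>1$,
$$\frac1{D(p\la)}\int_KU_\psi^p\,dk\leq\frac1{D'(p\la)}\int_K(U'_\psi)^p\,dk\leq1 .$$
\end{corollary}

\begin{proof}
For $l\in L'$ we have $U_\psi(kl)=\|Pl^{-1}P'k^{-1}\psi\|^2$. We apply Theorem~\ref{main} to the group $L'$, its module $E'$ and the vector $P'k^{-1}\psi$. This gives
$$\int_{L'}U_\psi(kl)^p\,dl\leq\frac{D(p\la)}{D'(p\la)}\,U'_\psi(k)^p,$$
and integration over $k$ yields the first inequality. The second is Theorem~\ref{main} for $S'$. In the excluded cases $E=E'$ and $E'=V$, the corresponding inequality is a trivial equality.
\end{proof}

\noindent\textbf{Question.} Let $\dim E>1$. Does Theorem~\ref{convex} hold for every convex function $\Phi$?

\begin{example}
Let $K=SU(d)$, $d\geq3$, act on the traceless matrices with the Hilbert--Schmidt norm, and let $S$ consist of all simple roots but the first. The bundle is the tangent bundle of the projective space, and $a=1$. With $x=ke_1$ and $A=\psi^*$, the Husimi function is the variance $\|Ax\|^2-|\ip{Ax}{x}|^2$. So, for a traceless matrix $A$ of norm $1$, for $p>1$ and for the normalized measure $dx$ on the unit sphere of $\C^d$,
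$$\int\big(\|Ax\|^2-|\ip{Ax}{x}|^2\big)^p\,dx\leq\frac{d-1}{d-1+2p}\prod_{j=1}^{d-2}\frac j{j+p}.$$
Equality holds exactly when $A$ has rank one.
\end{example}

\section{The Wehrl inequalities for fermionic density matrices}

Let $1\leq q\leq n<d$ and let $\psi\in\Lambda^n\C^d$ be a unit vector. It is a \textit{Slater determinant} if it is the exterior product of $n$ orthonormal vectors.

\begin{definition}
For $f\in\Lambda^q\C^d$ let $\iota_f$ be the adjoint of exterior multiplication by $f$. The \textit{$q$-particle reduced density matrix} of $\psi$ is the positive operator $\Gamma_\psi$ on $\Lambda^q\C^d$ with $\ip{\Gamma_\psi f}{f}=\|\iota_f\psi\|^2$. Its \textit{Husimi function} is defined on the Grassmannian of $q$-planes $x\subset\C^d$ by
$$h_\psi(x)=\ip{\Gamma_\psi f_x}{f_x},$$
where $f_x$ is the exterior product of an orthonormal basis of $x$.
\end{definition}

Thus $h_\psi(x)$ is the probability that $q$ orthonormal orbitals spanning $x$ are all occupied. We write $dx$ for the invariant probability measure on the Grassmannian.

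\begin{theorem}\label{fermions}
For $p>1$ and for $q-n-1<p<0$ we have
$$\int h_\psi^p\,dx\leq\prod_{i=1}^q\prod_{j=n+1}^d\frac{j-i}{j-i+p},$$
and the opposite inequality holds for $0<p<1$. Moreover,
$$-\binom dq\binom nq^{-1}\int h_\psi\log h_\psi\,dx\geq\sum_{i=1}^q\sum_{j=n+1}^d\frac1{j-i+1}.$$
In each case the two sides differ by at least a positive constant, independent of $\psi$, times $1-\max_\va|\ip{\psi}{\va}|^2$, where $\va$ runs over the Slater determinants. Equality holds if and only if $\psi$ is a Slater determinant.
\end{theorem}

\begin{proof}
Take $K=SU(d)$, $V=\Lambda^n\C^d$ and $v=e_1\wedge\dots\wedge e_n$, so that the coherent states are the Slater determinants. Let $S$ consist of all simple roots but the $q$-th. This set is effective. Exterior multiplication by $f=e_1\wedge\dots\wedge e_q$ is a partial isometry from $\Lambda^{n-q}\C^d$ to $V$ with range $E$. Hence $U_\psi(k)=\|\iota_{kf}\psi\|^2=h_\psi(x)$, where $x$ is spanned by $ke_1,\dots,ke_q$.

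The set $\Delta(\n)$ consists of the roots $\gamma=\ve_i-\ve_j$ with $i\leq q<j$. For such a root $(\rho,\gamma^\vee)=j-i$, while $(\la,\gamma^\vee)$ is $1$ if $j>n$ and $0$ otherwise. In particular $a=n+1-q$. Finally
$$\frac{\dim E}{\dim V}=\binom{d-q}{n-q}\binom dn^{-1}=\binom nq\binom dq^{-1}.$$
All the assertions now follow from Theorem~\ref{main}.
\end{proof}

\begin{remark}
For $q<n$ the bundle has rank $\binom{d-q}{n-q}>1$. For $q=1$ the inequalities are elementary: $0\leq\Gamma_\psi\leq1$ and ${\rm Tr}\,\Gamma_\psi=n$, so $\Gamma_\psi$ is a convex combination of the one-particle matrices of Slater determinants. This argument fails for $q=2$. For a Slater determinant $\Gamma_\psi$ is a projection, whereas for the pairing states of Yang \cite{Y} it can have an eigenvalue close to $n/2$. In particular Slater determinants do not, in general, maximize ${\rm Tr}\,\Gamma_\psi^p$ for large $p$. By Theorem~\ref{fermions}, they nevertheless maximize $\int h_\psi^p\,dx$ for every $p>1$.
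\end{remark}

\end{document}
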